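\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\bG}{\mathbb G}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Epi}{Epi}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\trdeg}{trdeg}
\setlist[enumerate]{label=(\alph*)}

\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rmks}{Remarks}
\numberwithin{equation}{section}

\begin{document}

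\title[A Birational Anabelian Hom-Theorem]{A Birational Anabelian Hom-Theorem over Algebraically Closed Fields in Arbitrary Dimension and Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rovinsky and L\"udtke showed that an extension $F|k$ of algebraically closed fields of transcendence degree one is functorially determined by the topological group $\Aut(F|k)$. We prove the Hom-form of their theorem, for all finite transcendence degrees and all characteristics: a surjective homomorphism from any open subgroup of $\Aut(F|k)$ onto $\Aut(F'|k')$ either has open kernel or is induced by a field embedding $F'\hookrightarrow F$, unique up to Frobenius twists. The homomorphism is not assumed to be continuous.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Birational anabelian statements come in two strengths. An Isom-form says that isomorphisms of Galois groups arise from isomorphisms of fields, and a Hom-form says that homomorphisms with large image arise from embeddings of fields. For function fields of curves over an algebraically closed field $k$ both fail, because the absolute Galois group is free \cite{harbater,pop-covers}. Rovinsky \cite{rovinsky} in characteristic zero and L\"udtke \cite{luedtke} in general obtained an Isom-form by passing to the group of all $k$-automorphisms of the algebraic closure. In this article we prove the corresponding Hom-form. It holds in every dimension, and the two dimensions and the two base fields may differ.

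Throughout, $F|k$ and $F'|k'$ are extensions of algebraically closed fields of finite transcendence degree $\geq 1$. The group $G_{F|k}=\Aut(F|k)$ carries the topology of pointwise convergence, in which it is totally disconnected and locally compact. Its compact subgroups generate an open normal subgroup $G^\circ_{F|k}$. A \textbf{function field in $F$} is a finitely generated subextension $K|k$ with $\overline K=F$. We write $K^i$ for its perfect closure and $U_K=\Aut(F|K)$ for its absolute Galois group.

An \textbf{embedding} $\sigma\colon F'|k'\hookrightarrow F|k$ is a field homomorphism $F'\to F$ such that $\sigma k'\subseteq k$ and $\sigma F'$ is linearly disjoint from $k$ over $\sigma k'$. The stabiliser $G_\sigma$ of the subfield $\sigma F'$ is an open subgroup of $G_{F|k}$, and there is a surjective homomorphism
\[
\Phi(\sigma)\colon G_\sigma\longrightarrow G_{F'|k'},\qquad h\longmapsto\sigma^{-1}\circ h\circ\sigma
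\]
(Lemma~\ref{lem-phi}). We say that $\Phi(\sigma)$ and its restrictions are \textbf{induced} by $\sigma$. Unless $\sigma$ is an isomorphism, $G_\sigma$ is a proper subgroup, so a Hom-form has to deal with partially defined homomorphisms.

\begin{thmalpha}\label{thm-A}
Let $K|k$ and $K'|k'$ be function fields in $F$ and $F'$, and let $H$ be any group with $U_K\subseteq H\subseteq G_{F|k}$. Every surjective homomorphism of abstract groups $\lambda\colon H\to G_{F'|k'}$ with $1\neq\lambda(U_K)\subseteq U_{K'}$ is induced by an embedding $\sigma\colon F'|k'\hookrightarrow F|k$ with $\sigma K'\subseteq K$. The embedding is unique up to Frobenius twists.
\end{thmalpha}

In terms of models $X$ of $K$ and $X'$ of $K'$, the homomorphism thus comes from a dominant rational map $X\dashrightarrow X'\times_{k'}k$, and every such map occurs. We deduce this from a statement in which no function fields are marked. A \textbf{partial epimorphism} from $G_{F|k}$ to $G_{F'|k'}$ is a surjective homomorphism of abstract groups $H\to G_{F'|k'}$, where $H\subseteq G_{F|k}$ is an open subgroup and the kernel is not open. As for rational maps, we identify two of them if they agree on an open subgroup. Let $\Epi(G_{F|k},G_{F'|k'})$ be the resulting set, and let $\Hom^i(F'|k',F|k)$ be the set of embeddings modulo composition with integral powers of Frobenius.

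\begin{thmalpha}\label{thm-B}
Every partial epimorphism is induced by an embedding, and we obtain a bijection
\[
\Phi\colon\Hom^i(F'|k',F|k)\longrightarrow\Epi(G_{F|k},G_{F'|k'}).
\]
\end{thmalpha}

Surjectivity can be weakened to density, in the spirit of the theorem of Borel and Tits on abstract homomorphisms of simple algebraic groups \cite{borel-tits}.

\begin{thmalpha}\label{thm-C}
Let $K$ be a function field in $F$, let $U_K\subseteq H\subseteq G_{F|k}$, and let $\lambda\colon H\to G_{F'|k'}$ be a homomorphism of abstract groups with dense image.
\begin{enumerate}
\item The map $\lambda$ is continuous. It is induced by an embedding if and only if some prime $\ell\neq\Char(k),\Char(k')$ divides the order of the profinite group $\lambda(U_K)$.
\item If $\Char(k)=\Char(k')=0$, then $\lambda$ has open kernel or is induced by an embedding.
\item If $H\supseteq G^\circ_{F|k}$, then $\lambda$ is trivial on $G^\circ_{F|k}$ or is induced by an isomorphism $F'|k'\cong F|k$.
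\end{enumerate}
\end{thmalpha}

Examples at the end of Section~\ref{sec-main} show that neither the condition on the kernel nor the one on the image can be omitted. We do not know whether (b) also holds in positive characteristic.

The closest earlier results are those of \cite{rovinsky} and \cite{luedtke}. The main theorem of \cite{luedtke} is the case of Theorem~\ref{thm-B} in which $\trdeg(F|k)=1$, $H=G_{F|k}$ and $\lambda$ is an isomorphism of topological groups. In higher dimension, topological isomorphisms fall under Bogomolov's programme \cite{bogomolov}; see \cite{bt,pop-bogomolov} for $k=\overline{\mathbb F}_p$ and the recent preprint \cite{openai} for general $k$. We do not use those reconstruction theorems. For Hom-forms over arithmetic base fields, see \cite{mochizuki,saidi-tamagawa}.

The proofs in \cite{rovinsky,luedtke} match up the function fields and the decomposition groups on the two sides. This is not possible here, since $\lambda$ may have a large kernel and nothing is known about $H$. We instead pull back the $\ell$-adic Kummer class of an element $x'\in F'$. A lift of the substitution $x'\mapsto x'^m$ has the resulting class as an eigenvector, and this forces the class to come from a semiabelian variety (Section~\ref{sec-algebraic}). From there we find a rational function field in $F$ (Section~\ref{sec-rational}). That step uses Bogomolov's idea of testing algebraic dependence by cup products and valuations of rank two, and Rovinsky's idea of recognising $\mathbb P^1$ by the action of $\PGL(2)$. For continuity (Section~\ref{sec-continuity}) we use the classical device of the discontinuity group, together with methods from the theory of commensurated subgroups; compare \cite{crw,shalom-willis}.

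\section{Injectivity}\label{sec-injectivity}

We abbreviate $G=G_{F|k}$ and $G'=G_{F'|k'}$, and let $p$ be the characteristic exponent of $k$. By the Galois-type correspondence \cite[Lemma~3.2, Theorem~3.3]{luedtke}, the compact open subgroups of $G$ are the groups $U_K$, the fixed field of $U_K$ is $K^i$, and every compact subgroup $W$ equals $\Gal(F|F^W)$. The group $G$ is torsion-free by the theorem of Artin and Schreier. It acts transitively on $F\setminus k$, and hence so does every dense subgroup.

\begin{lem}\label{lem-phi}
For every embedding $\sigma$, the subgroup $G_\sigma$ is open and $\Phi(\sigma)$ is continuous, open and surjective. If $G^\circ\subseteq G_\sigma$, then $\sigma F'=F$ and $\sigma k'=k$.
\end{lem}

\begin{proof}
Regard $\sigma$ as an inclusion, and choose transcendence bases $T'$ of $F'|k'$ and $T''$ of $F|F'k$. By linear disjointness, every element of $G'$ extends to a $k$-automorphism of $F'k$, and then to an element of $G$ fixing $T''$. So $\Phi(\sigma)$ is surjective. Moreover, $U_{k(T',T'')}$ lies in $G_\sigma$ and is mapped continuously onto $U_{k'(T')}$. This gives the first assertion.

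Let $t\in T'$. The substitutions $t\mapsto a-t$ with $a\in k$ and the permutations of $T'\cup T''$ are automorphisms of finite order of $k(T',T'')$, so their extensions to $F$ lie in $G^\circ$. If these preserve $F'$, then $F'$ contains $k(T',T'')$. Hence $F'=F$ and $k'=F'\cap k=k$.
\end{proof}

Fix a prime $\ell\neq\Char(k),\Char(k')$, and identify $\bZ_\ell(1)$ with $\bZ_\ell$ for both base fields. For a function field $K$ in $F$, Kummer theory describes the continuous characters of $U_K$ as
\[
H^1(K):=\Hom(U_K,\bQ_\ell)=\bigl(\varprojlim\nolimits_j K^\times/K^{\times\ell^j}\bigr)\otimes\bQ .
\]
Restriction to an open subgroup is injective, and we put $\cH(F)=\bigcup_K H^1(K)$. The group $G$ acts on $\cH(F)$ by $(g\xi)(u)=\xi(g^{-1}ug)$, and the Kummer map
\[
\kappa\colon F^\times/k^\times\longrightarrow\cH(F)
\]
is an equivariant map of $\bQ$-vector spaces. A continuous homomorphism $\lambda\colon H\to G'$ on an open subgroup of $G$ gives a linear map $\lambda^*\colon\cH(F')\to\cH(F)$ with $\lambda^*(\lambda(h)\eta)=h\lambda^*(\eta)$.

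Every normalised discrete valuation $v$ of $K|k$ extends to a linear form $v\colon H^1(K)\to\bQ_\ell$, whose kernel consists of the classes unramified at $v$. Since $K^\times/k^\times$ embeds in the divisor group of a normal projective model, it follows that
\begin{equation}\label{eq-kummer}
(F^\times/k^\times)\otimes_\bQ\bQ_\ell\longrightarrow\cH(F)\quad\text{is injective.}
\end{equation}

\begin{prop}\label{prop-injective}
If $\Phi(\sigma_1)$ and $\Phi(\sigma_2)$ agree on an open subgroup, then $\sigma_2$ is a Frobenius twist of $\sigma_1$.
\end{prop}

\begin{proof}
We have $\Phi(\sigma_i)^*\kappa(x')=c_i\,\kappa(\sigma_ix')$, where $c_i\in\bZ_\ell^\times$ describes $\sigma_i$ on roots of unity. So $\kappa\circ\sigma_2=c\cdot\kappa\circ\sigma_1$ for some $c\neq0$, which is rational by \eqref{eq-kummer}. After a Frobenius twist, $c=r/s$ with integers $r,s$ prime to $p$. Let $x'\in F'\setminus k'$ and $x_i=\sigma_ix'$. Then $x_2^s/x_1^r$ and $(x_2-1)^s/(x_1-1)^r$ are constants, so in $\Omega^1_{k(x_1,x_2)|k}$ we have
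\[
s\,\frac{dx_2}{x_2}=r\,\frac{dx_1}{x_1},\qquad s\,\frac{dx_2}{x_2-1}=r\,\frac{dx_1}{x_1-1}.
\]
This space is non-zero and spanned by $dx_1$ and $dx_2$, so none of the four terms vanishes. Dividing one equation by the other gives $x_1=x_2$. As $F'\setminus k'$ generates $F'$, we get $\sigma_1=\sigma_2$.
\end{proof}

\section{Automatic Continuity}\label{sec-continuity}

Most of this section is devoted to the following result.

\begin{thm}\label{thm-continuity}
Let $H$ be a totally disconnected locally compact group. Every homomorphism of abstract groups $\lambda\colon H\to G_{F|k}$ with dense image is continuous.
\end{thm}

For a closed subgroup $V$ and an element $g$ of a Hausdorff group, put
\[
d_V(g)=(gVg^{-1}:V\cap gVg^{-1}).
\]
Then $d_V(gh)\leq d_V(g)\,d_V(h)$. We quote three results.
\begin{enumerate}[label=(R\arabic*)]
\item\label{R-simple} Every non-trivial closed subgroup of $G$ normalised by $G^\circ$ contains $G^\circ$ \cite[Theorem~2.9, and Appendix~B for positive characteristic]{rovinsky-motives}.
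\item\label{R-scale} For a compact open subgroup $U\subseteq G$, the \textbf{scale} $s(g)=\lim_j d_U(g^j)^{1/j}$ is a positive integer which is independent of $U$ and locally constant in $g$ \cite{willis,moeller}. The formula shows that $s(g^r)=s(g)^r$ for $r\geq1$, and that $s(gh)\leq s(g)s(h)$ if $g$ and $h$ commute.
\item\label{R-BL} If $d_V$ is bounded on a subgroup $Q$, then $Q$ normalises a subgroup commensurable with $V$ \cite{bergman-lenstra}. Passing to the closure, we may take this subgroup to be closed.
\end{enumerate}

\begin{lem}\label{lem-baire}
If $V$ is closed and $d_V$ is finite on a compact subgroup $P$, then $d_V$ is bounded on $P$.
\end{lem}

\begin{proof}
We have $d_V(g)>j$ if and only if there are $v_0,\dots,v_j\in V$ with $gv_a^{-1}v_bg^{-1}\notin V$ for all $a\neq b$. So the sets $\{g\in P: d_V(g)\leq j\}$ are closed. By Baire's theorem one of them has an interior point in $P$. Finitely many translates of it cover $P$, and submultiplicativity gives the bound.
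\end{proof}

\begin{lem}\label{lem-scale}
The group $G^\circ$ contains an element of scale $>1$.
\end{lem}

\begin{proof}
Choose a transcendence basis $x,t_2,\dots,t_n$ of $F|k$, and put $k_0=k(t_2,\dots,t_n)$ and $K=k_0(x)$. Let $A$ be the algebraic closure of $K$ in $k_0(\!(x)\!)$, embedded in $F$ over $K$. For $m\geq2$ prime to $p$, consider
\[
y=(1-x^m)^{1/m}=1-x^m/m+\cdots\in A.
\]
The substitution $x\mapsto1-y$ in Laurent series maps $A$ into itself. It extends to a $k_0$-endomorphism $g$ of $F$, which is an automorphism because the transcendence degree is finite. The series $g^jx$ has order $m^j$, so the extension $K\cdot g^jK\,|\,g^jK$ has a place of ramification index $m^j$. Its separable degree $d_{U_K}(g^j)$ is therefore at least $m^j$, and $s(g)\geq m$.

Choose $k_0$-automorphisms $g_1,g_2$ of $F$ with $g_1x=y$ and $g_2y=1-y$. Then $g_1$, $g_2$ and $g^{-1}g_2g_1$ fix $x^m(1-x^m)$, $y(1-y)$ and $x$, respectively. So each of them lies in a compact subgroup, and $g\in G^\circ$.
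\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-continuity}]
\emph{Step 1. Preimages of compact open subgroups are closed.}
Let $D=\bigcap_P\overline{\lambda(P)}$, where $P$ runs through the compact open subgroups of $H$. This closed subgroup is normalised by $\lambda(H)$, hence by $G$. An element $u\in P$ is the product of a pro-$2$ element $a$ and a pro-odd element $b$ of $\overline{\langle u\rangle}$. For every $j$, the element $a$ is a $3^j$th power and $b$ is a $2^j$th power. By \ref{R-scale} we get $s(\lambda a)=s(\lambda b)=1$, and so $s(\lambda u)=1$. Thus $s=1$ on $\overline{\lambda(P)}$. Lemma~\ref{lem-scale} and \ref{R-simple} now give $D=1$.

Let $U\subseteq G$ be a compact open subgroup, and let $h$ lie in the closure of $\lambda^{-1}(U)$. The compact sets $U\cap\lambda(h)\overline{\lambda(P)}$ are non-empty and form a filtered family. So $U\cap\lambda(h)D\neq\emptyset$, that is, $\lambda(h)\in U$.

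\emph{Step 2. The image of a compact open subgroup $P\subseteq H$ normalises some $U_L$.}
With $U$ as above, put $V=\lambda^{-1}(U)$. Since $\lambda(V)$ is dense in $U$, we have $d_V(h)=d_U(\lambda h)<\infty$ for all $h\in H$. By Step~1 and Lemma~\ref{lem-baire}, $d_U$ is bounded on $\lambda(P)$. By \ref{R-BL}, $\lambda(P)$ normalises a compact open subgroup, which is $U_L$ for a function field $L$.

\emph{Step 3. Stabilisers are open.}
Let $C$ be a smooth projective curve of genus $\geq2$ over $k$. Choose non-constant points $c_1,\dots,c_n\in C(F)$ which generate a function field $K$ in $F$. As $\lambda(H)$ is transitive on $F\setminus k$, there are $h_1,\dots,h_r\in H$ such that $K$ lies in the compositum $L_1$ of the fields $\lambda(h_j)L$. The image of $P_1=\bigcap_jh_jPh_j^{-1}$ normalises $U_{L_1}$. So $P_1$ acts on $L_1^i$ and on the set $C(L_1^i)\setminus C(k)$.

This set is countable. Indeed, embed $C$ in its Jacobian $J$. For every function field $E$, the group $J(E)/J(k)$ is finitely generated by the Lang--N\'eron theorem. The map to it from $C(E)\setminus C(k)$ has finite fibres, because only finitely many translations preserve $C$. Finally, $L_1^i$ is a countable union of function fields.

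The stabiliser $P_1\cap\lambda^{-1}(U_K)$ of $(c_1,\dots,c_n)$ therefore has countable index in $P_1$. It is closed by Step~1, hence open by Baire's theorem. So some element of $F\setminus k$ has open stabiliser in $H$. By transitivity all of them do, which means that $\lambda$ is continuous.
\end{proof}

The same tools give the fact that will let us pass from Theorem~\ref{thm-C} to Theorem~\ref{thm-B}.

\begin{prop}\label{prop-commensurated}
Let $W\neq1$ be a compact subgroup of $G_{F|k}$ which is commensurable with all its conjugates. Then every prime $\ell\neq\Char(k)$ divides the order of $W$.
\end{prop}

\begin{proof}
Let $K$ be a function field in $F$. By Lemma~\ref{lem-baire} and \ref{R-BL}, $U_K$ normalises a closed subgroup commensurable with $W$. Its intersection $W_1$ with $U_K$ is normal in $U_K$ and still commensurable with $W$. As $G$ is torsion-free, $W_1$ is infinite, so it has a proper open subgroup $W_2$ contained in $W$. The fixed field of $W_2$ in $K^{\mathrm{sep}}$ is a proper finite separable extension of a Galois extension of the Hilbertian field $K$. By Weissauer's theorem \cite[Theorem~13.9.1]{fried-jarden}, such a field is Hilbertian. In particular it has an extension of degree $\ell$.
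\end{proof}

\section{Detecting Algebraic Kummer Classes}\label{sec-algebraic}

For a semiabelian variety $A$ over $k$, put $A(F|k)=A(F)/A(k)$. This is a $\bQ$-vector space with an action of $G$. For every function field $K$ in $F$ we have
\begin{equation}\label{eq-invariants}
A(F|k)^{U_K}=\bigl(A(K)/A(k)\bigr)\otimes\bQ,
\end{equation}
because the sum over a $U_K$-orbit lies in $A(K^i)$, and $A(K^i)/A(K)$ is a torsion group. Kummer theory attaches to $a\in A(F)$ a linear map
\[
a^*\colon H^1(A,\bQ_\ell)=\Hom(T_\ell A,\bQ_\ell)\longrightarrow\cH(F).
\]
It is additive and $G$-equivariant in $a$, and it vanishes for $a\in A(k)$. We say that $a$ \textbf{generates} $A$ if it does not lie in $A_1(F)+A(k)$ for any proper semiabelian subvariety $A_1$.

\begin{defi}
A class $\xi\in\cH(F)$ is \textbf{algebraic} if $\xi=a^*\omega$ for some $A$, some $a\in A(F)$ and some $\omega\in H^1(A,\bQ_\ell)$. The triple $(A,a,\omega)$ is a \textbf{minimal presentation} of $\xi$ if $\dim A$ is as small as possible.
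\end{defi}

By \cite{dejong}, every function field has a finite extension with a smooth projective model $X$. For a dense open subset $X_0\subseteq X$, the map from $X_0$ to its semiabelian Albanese variety induces an isomorphism on $H^1(-,\bQ_\ell)$ \cite[\S4]{spiess-szamuely}. One consequence is that
\begin{equation}\label{eq-generates}
a^*\text{ is injective if $a$ generates $A$.}
\end{equation}
Indeed, $a$ is given by a morphism on some $X_0$, and the induced homomorphism from the Albanese variety to $A$ is surjective.

\begin{prop}\label{prop-eigen}
Let $\xi\in\cH(F)$. If $g\xi=m\xi$ for some $g\in G$ and some integer $m\geq2$ prime to $\ell p$, then $\xi$ is algebraic.
\end{prop}

\begin{proof}
Choose a function field $K$ with $\xi\in H^1(K)$ which has a smooth projective model $X$. Let $\cD$ be the set of valuations of $K$ given by the prime divisors of $X$. A rational function has only finitely many zeros and poles, so
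\begin{equation}\label{eq-decay}
\{v\in\cD:|v(\xi)|_\ell\geq\varepsilon\}\text{ is finite for every }\varepsilon>0.
\end{equation}

Put $L=K\cdot gK$. The valuations of $L$ above $\cD$ and those above $g\cD$ are given by the prime divisors of two normal models of $L$. So these two sets agree up to finitely many elements. Since a separable extension is generically \'etale, almost all of these valuations have ramification indices over $K$ and over $gK$ which are powers of $p$. Hence there is a finite set $\Sigma\subseteq\cD$ with the following property: each $v\in\cD\setminus\Sigma$ has an extension $w$ to $L$ which lies above $gv^+$ for some $v^+\in\cD$, and both ramification indices of $w$ are powers of $p$. From
\[
e(w|gv^+)\,v^+(\xi)=w(g\xi)=m\,w(\xi)=m\,e(w|v)\,v(\xi)
\]
we get $v^+(\xi)\in m\,p^{\bZ}\,v(\xi)$.

Suppose that $v(\xi)\neq0$ for infinitely many $v\in\cD$. By \eqref{eq-decay} we can choose $v_0\in\cD$ such that $|v_0(\xi)|_\ell$ is non-zero and differs from $|v(\xi)|_\ell$ for all $v\in\Sigma$. Passing from $v$ to $v^+$ preserves this absolute value. So the recursion $v_{j+1}=v_j^+$ never enters $\Sigma$, and is defined for all $j$. The numbers $v_j(\xi)\in m^jp^\bZ v_0(\xi)$ are pairwise distinct, hence so are the $v_j$. This contradicts \eqref{eq-decay}.

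Thus $\xi$ is ramified along only finitely many prime divisors of $X$. By purity it lies in $H^1(X_0,\bQ_\ell)$, where $X_0$ is their complement. It therefore comes from the Albanese variety of $X_0$.
\end{proof}

\begin{prop}\label{prop-V}
Let $\xi$ be algebraic with minimal presentation $(A,a,\omega)$, and let $B$ be a semiabelian variety over $k$. The subspace
\[
V_B(\xi)=\{\varphi(a):\varphi\in\Hom(A,B)\otimes\bQ\}\subseteq B(F|k)
\]
does not depend on the presentation, and the following hold for $g\in G$.
\begin{enumerate}
\item $V_B(g\xi)=gV_B(\xi)$.
\item If $g\xi=\epsilon\xi$ with $\epsilon=\pm1$, then $g$ acts on $V_B(\xi)$ as multiplication by $\epsilon$.
\item If $V_B(\xi)=0$ for all abelian varieties $B$, then $\xi=\sum_ic_i\kappa(f_i)$, where the $f_i$ form a basis of $V_{\bG_m}(\xi)$ and the $c_i\in\bQ_\ell$ are linearly independent over $\bQ$.
\end{enumerate}
\end{prop}

\begin{proof}
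By minimality, $a$ generates $A$, and $\omega$ has non-zero restriction to every non-zero semiabelian subvariety. Otherwise we could replace $A$ by a subvariety or a quotient.

Let $(A_1,a_1,\omega_1)$ and $(A_2,a_2,\omega_2)$ be minimal presentations of $\xi$. After a translation by a $k$-point, $(a_1,a_2)$ generates a semiabelian subvariety $C\subseteq A_1\times A_2$. Both projections from $C$ are surjective, and $\omega_1$ and $\omega_2$ have the same pullback to $C$ by \eqref{eq-generates}. The reduced identity component of $\ker(C\to A_1)$ is thus a subvariety of $A_2$ on which $\omega_2$ vanishes, so it is zero. By symmetry both projections are isogenies. This proves the independence, and (a) follows since $(A,ga,\omega)$ is a minimal presentation of $g\xi$.

In (b) we have $(ga-\epsilon a)^*\omega=0$. By \eqref{eq-generates}, $\omega$ vanishes on the subvariety generated by a suitable translate of $ga-\epsilon a$. That subvariety is therefore zero, and $ga=\epsilon a$ in $A(F|k)$.

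In (c), $A$ has no non-zero abelian quotient, so $A=\bG_m^r$. Let $f_i$ and $c_i$ be the coordinates of $a$ and $\omega$. The $f_i$ are independent in $F^\times/k^\times$ because $a$ generates $A$. The $c_i$ are independent over $\bQ$ because $\omega$ is non-zero on every one-dimensional subtorus.
\end{proof}

\section{Detecting Rational Function Fields}\label{sec-rational}

In this section $H\subseteq G$ is an open subgroup, and $\lambda\colon H\to G'$ is a homomorphism subject to the following hypothesis.
\begin{enumerate}[label=(H)]
\item\label{hyp} The map $\lambda$ is continuous, $\lambda(H)$ is transitive on $F'\setminus k'$, and a prime $\ell\neq\Char(k),\Char(k')$ divides the order of $\lambda(P)$ for some compact open subgroup $P\subseteq H$.
\end{enumerate}
We use this prime $\ell$ to define the $H$-equivariant homomorphism
\[
\xi=\lambda^*\circ\kappa\colon F'^\times/k'^\times\longrightarrow\cH(F).
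\]

\begin{prop}\label{prop-coordinate}
Let $x'\in F'\setminus k'$. There are an element $x\in F\setminus k$, a field homomorphism $\iota\colon k'\to k$ and a constant $c\in\bQ_\ell^\times$ such that $\xi(x')=c\,\kappa(x)$ and
\[
\lambda(h)x'=ax'+b\quad\Longrightarrow\quad hx=\iota(a)x+\iota(b)
\]
for all $h\in H$, $a\in k'^\times$ and $b\in k'$.
\end{prop}

We prepare the proof with three lemmas.

\begin{lem}\label{lem-nonzero}
For every $y'\in F'\setminus k'$, the class $\xi(y')$ is non-zero and algebraic.
\end{lem}

\begin{proof}
Some open subgroup $W\subseteq\lambda(P)$ has a continuous quotient of order $\ell$. So its fixed field contains an element $z'$ which is not an $\ell$th power in that field. The Kummer character of $z'$ is non-zero on $W$. As $\bQ_\ell$ is torsion-free, it is non-zero on every open subgroup of $W$, and hence $\xi(z')\neq0$. By transitivity, $\xi(y')\neq0$.

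Let $m\geq2$ be prime to $\ell p$, and choose $h\in H$ with $\lambda(h)y'=y'^m$. Then $h\xi(y')=m\xi(y')$, and Proposition~\ref{prop-eigen} applies.
\end{proof}

Fix $x'\in F'\setminus k'$ and put
\[
S=\{h\in H:\lambda(h)x'=x'\},\qquad N=\{h\in H:\lambda(h)\,k'(x')=k'(x')\}.
\]
By transitivity, $N/S\cong\Aut(k'(x')|k')\cong\PGL(2,k')$, which is a simple group. Since $S$ is open, we can fix a function field $K$ in $F$ with $U_K\subseteq S$. For a semiabelian variety $B$ over $k$, let
\[
M_B=\sum_{y'\in k'(x')^\times}V_B(\xi(y'))\subseteq B(F|k).
\]
By Proposition~\ref{prop-V}, $N$ preserves $M_B$ and $S$ acts trivially on it. So \eqref{eq-invariants} gives
\begin{equation}\label{eq-M}
M_B\subseteq\bigl(B(K)/B(k)\bigr)\otimes\bQ .
\end{equation}

\begin{lem}\label{lem-toric}
We have $V_B(\xi(x'))=0$ for every abelian variety $B$. The space $M=M_{\bG_m}$ has infinite dimension, and $N/S$ acts faithfully on it.
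\end{lem}

\begin{proof}
Suppose that $B$ is semiabelian and $V_B(\xi(x'))\neq0$. An element of $N$ inducing $x'\mapsto1/x'$ acts on this space as $-1$. So the simple group $N/S$ acts faithfully on $M_B$. It contains elements of arbitrarily large finite order, which $\mathrm{GL}(r,\bQ)$ does not. Hence $M_B$ has infinite dimension. For abelian $B$ this contradicts \eqref{eq-M} and the Lang--N\'eron theorem. As $\xi(x')\neq0$, Proposition~\ref{prop-V}(c) now shows that $V_{\bG_m}(\xi(x'))\neq0$, and the argument applies to $B=\bG_m$.
\end{proof}

Since $x'$ was arbitrary, the first assertion holds for all elements of $F'\setminus k'$. By Proposition~\ref{prop-V}(c) and \eqref{eq-M}, after rescaling the bases we can write
\begin{equation}\label{eq-expansion}
\xi(x')=\sum_{i=1}^rc_i\,\kappa(f_i),\qquad \xi(y')=\sum_jd_j\,\kappa(g_j)\quad\text{for }y'\in k'(x')^\times,
\end{equation}
with $f_i,g_j\in K\setminus k$. Each of the families $(c_i)$ and $(d_j)$ is linearly independent over $\bQ$. As $y'$ varies, the $g_j$ span $M$. Let $E$ be the algebraic closure of $k(f_1,\dots,f_r)$ in $K$.

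\begin{lem}\label{lem-curve}
We have $M\subseteq(E^\times/k^\times)\otimes\bQ$ and $\trdeg(E|k)=1$.
\end{lem}

\begin{proof}
Call a discrete valuation $v$ of $K|k$ \emph{transversal} if its residue field is finitely generated over $k$, all $f_i$ are units at $v$, and at least one residue $\bar f_i$ is non-constant. We claim that $v(g_j)=0$ for transversal $v$ and all $g_j$ in \eqref{eq-expansion}.

The classes $\xi(x')$ and $\xi(y')$ are pulled back along the homomorphism from $U_K$ to the absolute Galois group of $k'(x')$. That group has cohomological dimension $1$. So their cup product vanishes in $\varprojlim_\nu H^2(K,\bZ/\ell^\nu)$. Choose a discrete valuation $u$ of the residue field of $v$, trivial on $k$, with $u(\bar f_i)\neq0$ for some $i$. The residue map at $v$ followed by the one at $u$ sends $\kappa(f_i)\cup\kappa(g_j)$ to $u(\bar f_i)\,v(g_j)$, up to a universal sign. Therefore
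\[
\Bigl(\sum_ic_i\,u(\bar f_i)\Bigr)\Bigl(\sum_jd_j\,v(g_j)\Bigr)=0 .
\]
The first factor is non-zero by the independence of the $c_i$. The claim now follows from the independence of the $d_j$.

If some $g_j$ were not in $E$, it would be transcendental over $E$, and would vanish along a prime divisor of a normal projective model of $K|E$. The corresponding valuation is trivial on $E$, hence transversal, contrary to the claim. This proves the first assertion.

Let $R$ be the integral closure of $k[f_1^{\pm1},\dots,f_r^{\pm1}]$ in $E$. It is a finitely generated normal $k$-algebra with fraction field $E$. Suppose that $\trdeg(E|k)\geq2$, and let $\mathfrak p\subset R$ be a prime of height one. Then $R/\mathfrak p$ has positive dimension, so some $f_i$ is non-constant modulo $\mathfrak p$. A divisorial extension of $v_{\mathfrak p}$ to $K$ is thus transversal. By the claim, all $g_j$ are units of $R$. But $R^\times/k^\times$ is finitely generated, whereas $M$ has infinite dimension. Hence $\trdeg(E|k)=1$.
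\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-coordinate}]
By Lemma~\ref{lem-curve}, $\overline E$ is the algebraic closure of $k(f)$ for any $f$ representing a non-zero element of $M$. So $N$ preserves $\overline E$, and $N/S$ acts on the fixed field $E_1=\overline E{}^{\,S}$.

Given such an $f$, choose $g\in\overline E{}^\times$ whose class lies in $M$ and is independent of that of $f$. The locus of $(f,g)$ is a curve $Z\subseteq\bG_m^2$ which is not a translate of a subtorus. Hence only finitely many translations preserve $Z$. For $h\in S$ we have $(hf,hg)=(\alpha f,\beta g)$ with $\alpha,\beta\in k^\times$, and this point has locus $Z$ as well. So $(\alpha,\beta)$ is one of those translations, and a power of $f$ lies in $E_1$. It follows that $E_1\neq k$ and, by Lemma~\ref{lem-toric}, that $N/S$ acts faithfully on $E_1$.

The field $E_1$ is perfect and contained in $\overline E\cap K^i=E^i$. So it is the perfect closure of $E_0=E_1\cap E$, the function field of a curve. By \cite[Lemma~3.7]{luedtke}, $\Aut(E_0|k)$ is the kernel of a homomorphism $\Aut(E_1|k)\to\bZ$, so it contains the infinite simple group $N/S$. Curves of positive genus have virtually abelian automorphism groups. Hence $E_0$ is rational, and $N/S$ embeds in $\PGL(2,k)$.

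Let $\gamma_{a,b}\in N/S$ be the element with $x'\mapsto ax'+b$. These elements form a solvable group which is generated by divisible subgroups. Its Zariski closure in $\PGL(2,k)$ is therefore connected and solvable, and lies in a Borel subgroup. So $E_0=k(x)$ for some $x$ on which all $\gamma_{a,b}$ act by affine substitutions. The $\gamma_{1,b}$ are commutators, so $\gamma_{1,b}\,x=x+\iota(b)$ for an injective additive map $\iota\colon k'\to k$. The $\gamma_{a,0}$ with $a\neq1$ commute with each other but not with $\gamma_{1,1}$, so they have a common finite fixed point. After an affine change of $x$ we may assume that $\iota(1)=1$ and $\gamma_{a,0}\,x=\mu(a)x$ with $\mu(a)\in k^\times$. The relation $\gamma_{1,b}\gamma_{a,0}=\gamma_{a,0}\gamma_{1,ab}$ gives $\mu(a)\iota(b)=\iota(ab)$. Thus $\mu(a)=\iota(a)$, the map $\iota$ is a field homomorphism, and $\gamma_{a,b}\,x=\iota(a)x+\iota(b)$.

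Finally, $V_{\bG_m}(\xi(x'))$ lies in $(k(x)^\times/k^\times)\otimes\bQ$, and the $\gamma_{a,0}$ fix it elementwise by Proposition~\ref{prop-V}(b). A divisor on $\mathbb P^1_k$ which is invariant under the infinite group $\iota(k'^\times)$ is supported in $\{0,\infty\}$. So this space is spanned by $x$, and $\xi(x')=c\,\kappa(x)$ with $c\neq0$.
\end{proof}

\section{Proof of the Main Theorems}\label{sec-main}

\begin{thm}\label{thm-transitive}
Let $H\subseteq G$ be an open subgroup. Every homomorphism $\lambda\colon H\to G'$ satisfying \textup{\ref{hyp}} is induced by an embedding.
\end{thm}

\begin{proof}
Take $x',x,\iota,c$ as in Proposition~\ref{prop-coordinate}. Define $\sigma\colon F'\to F$ by
\[
\sigma|_{k'}=\iota,\qquad\sigma(\lambda(h)x')=hx\quad(h\in H).
\]
This is well defined because $S$ fixes $x$ and $\lambda(H)$ is transitive. It maps $F'\setminus k'$ into $F\setminus k$ and satisfies $\sigma\circ\lambda(h)=h\circ\sigma$. By equivariance, the properties of $x'$ carry over to all elements:
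\begin{equation}\label{eq-affine}
\sigma(ay'+b)=\iota(a)\,\sigma(y')+\iota(b)\qquad(y'\in F',\ a,b\in k'),
\end{equation}
and $\xi(y')=c\,\kappa(\sigma y')$ for $y'\neq0$. We write $y,z,t$ for $\sigma y',\sigma z',\sigma t'$. Since $\xi$ is a homomorphism and $\kappa$ is injective,
\begin{equation}\label{eq-mult}
\sigma(y'z')\in k^\times\cdot yz .
\end{equation}

\emph{Additivity.} Suppose first that $1,y,z$ are linearly independent over $k$. Then $y'+z'\notin k'$ by \eqref{eq-affine}. Applying \eqref{eq-affine} and \eqref{eq-mult} to $y'+z'=z'(1+y'/z')$, we find $\sigma(y'+z')=\alpha y+\beta z$ with $\alpha,\beta\in k$. The same argument for the pair $(y'+1,z')$ gives
\[
\alpha y+\beta z+1=\sigma(y'+1+z')=\alpha_1(y+1)+\beta_1z
\]
with $\alpha_1,\beta_1\in k$. Hence $\alpha=\alpha_1=1$, and $\beta=1$ by symmetry.

In general we may assume $y',z'\notin k'$, by \eqref{eq-affine}. By \eqref{eq-mult}, the $k$-span of the image of $\sigma$ contains all powers of $x$. So we can choose $t'$ such that $t$ is not in the span of $1,y,z,\sigma(y'+z')$. The cases already treated give
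\[
\sigma(y'+z')+t=\sigma(y'+z'+t')=y+\sigma(z'+t')=y+z+t .
\]

\emph{Multiplicativity.} Again we may assume $y',z'\notin k'$. Write $\sigma(y'z')=\alpha yz$ and $\sigma(y'(z'+1))=\beta y(z+1)$ with $\alpha,\beta\in k$. Additivity gives $\alpha z+1=\beta(z+1)$, so $\alpha=\beta=1$.

\emph{Linear disjointness.} Suppose that a family in $k$ is linearly independent over $\sigma k'$ but not over $\sigma F'$. Take a shortest relation $\sum_ia_iy_i=0$ among its members $a_i$, with $y_i\in\sigma F'$ and $y_1=1$. For $h\in H$, the relation $\sum_ia_i(hy_i-y_i)=0$ is shorter, so $H$ fixes every $y_i$. By transitivity all $y_i$ lie in $\sigma k'$, a contradiction.

Thus $\sigma$ is an embedding. Its equivariance says that $H\subseteq G_\sigma$ and $\lambda=\Phi(\sigma)|_H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-C}]
(a) Continuity is Theorem~\ref{thm-continuity}, applied to $F'|k'$. If a prime $\ell$ as in the statement exists, then \ref{hyp} holds and Theorem~\ref{thm-transitive} applies. Conversely, if $\lambda$ is induced by an embedding, then $\lambda(U_K)$ is open by Lemma~\ref{lem-phi}. By Kummer theory its order is divisible by every prime $\ell\neq\Char(k')$.

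(b) If the kernel is not open, then $\lambda(U_K)\neq1$, and (a) applies.

(c) The kernel is closed and normalised by $G^\circ$. If it does not contain $G^\circ$, it is trivial by \ref{R-simple}. Then $\lambda(U_K)\cong U_K$, so $\lambda$ is induced by an embedding by (a). This embedding is an isomorphism by Lemma~\ref{lem-phi}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-B}]
Since $G'$ is not discrete, Lemma~\ref{lem-phi} shows that each $\Phi(\sigma)$ is a partial epimorphism. It is unchanged by Frobenius twists, and $\Phi$ is injective by Proposition~\ref{prop-injective}.

Let $\lambda\colon H\to G'$ be a partial epimorphism, and choose $U_K\subseteq H$. By Theorem~\ref{thm-continuity}, $W=\lambda(U_K)$ is compact. It is non-trivial because the kernel is not open. As $U_K$ is commensurable with its conjugates in $H$ and $\lambda$ is surjective, $W$ is commensurable with its conjugates in $G'$. By Proposition~\ref{prop-commensurated} and Theorem~\ref{thm-C}(a), $\lambda$ is induced by an embedding.
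\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-A}]
As $G'$ is torsion-free, $\lambda(U_K)$ is infinite, so the kernel of $\lambda$ is not open. By Theorem~\ref{thm-B}, $\lambda$ is induced by an embedding $\sigma$ which is unique up to Frobenius twists. The inclusion $\lambda(U_K)\subseteq U_{K'}$ says that $U_K$ fixes $\sigma K'$, that is, $\sigma K'\subseteq K^i$. Since $K'|k'$ is finitely generated, a Frobenius twist of $\sigma$ maps $K'$ into $K$.
\end{proof}

\begin{rmks}\leavevmode
\begin{enumerate}[itemsep=1ex]
\item \emph{Surjections with open kernel exist.} Given $G'$, choose $k$ so large that $\PGL(2,k)$ contains a free group of rank $|G'|$, and let $F=\overline{k(x)}$. The automorphisms of $F$ extending elements of this free group form an open subgroup $H$, and $H/U_{k(x)}$ surjects onto $G'$.

\item \emph{An open image does not suffice.} Let $K$ and $K'$ be function fields of curves of genus $0$ and $1$ over $\overline\bQ$. Their absolute Galois groups are free of countable rank, so there is a continuous open homomorphism $U_K\cong U_{K'}\subseteq G'$. By L\"uroth's theorem, no embedding induces it.

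\item \emph{Density is needed even if $H=G$ and $\lambda$ is injective.} Let $k'\subseteq\Omega$ be the ultrapowers of $k\subseteq F$ along a non-principal ultrafilter on $\mathbb N$, and let $F'$ be the algebraic closure of $Fk'$ in $\Omega$. The action of $G$ on $\Omega$ gives an injective homomorphism $G\to G_{F'|k'}$. It is not even continuous. To see this, take $x\in F\setminus k$ and distinct $a_j\in k$. For every function field $K\ni x$, all but finitely many of the $x-a_j$ are independent modulo $K^{\times\ell}$. So $U_K$ moves the element $(\sqrt[\ell]{x-a_j})_j$ of $F'$.

\item Theorems~\ref{thm-B} and~\ref{thm-C} leave one possibility for a homomorphism with dense image and non-open kernel which is not induced by an embedding. It would be non-surjective, its domain would not contain $G^\circ$, and the order of $\lambda(U_K)$ would involve only the primes $\Char(k)$ and $\Char(k')$. We have neither excluded this nor found an example.
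\end{enumerate}
\end{rmks}

\end{document}
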